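# Entropic repulsion of the Discrete Gaussian surface throughout its rough phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the (2+1)D Discrete Gaussian model (ℤGFF) on an $L\times L$ box with zero boundary conditions and a hard floor at height zero. At low temperature the surface is a plateau, whose limit shape and layer-by-layer emergence were determined by Chen and Lubetzky (2026). In the rough phase, the floor has long been expected to act as it does on the real-valued Gaussian free field.

We confirm this at every temperature in the rough phase, the roughening point included. First, the height at distance $d$ from the boundary is $(\kappa+o(1))\log d$, where $\kappa^2/4$ is the coefficient of $\log L$ in the floor-free variance. Second, the level line of height $\alpha\kappa\log L$ runs at distance $L^{\alpha+o(1)}$ from the boundary for $\alpha<1$, and level $h$ emerges at side length $e^{(1+o(1))h/\kappa}$. Third, the probability that the floor-free surface is nonnegative on a bulk region $LD$ is $\exp(-(\frac1\pi\operatorname{cap}(D)+o(1))\log^2L)$, with a constant that does not depend on the temperature. The proofs are non-perturbative.

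## 1. Introduction

The Discrete Gaussian model, or integer-valued Gaussian free field (ℤGFF), is a standard model of a crystal surface with a roughening transition. For $\beta>0$ and a finite $V\subset\mathbb Z^2$, it is the law
$$\widehat\pi^0_V(\phi)\propto\exp\Big(-\beta\sum_{x\sim y}|\phi_x-\phi_y|^2\Big)\tag{1.1}$$
on functions $\phi:\mathbb Z^2\to\mathbb Z$ that vanish off $V$. Let $\pi_V^0$ be this law conditioned on $\phi\ge0$. A superscript $j$ in place of $0$ denotes the boundary value $j$.

Distances in $\mathbb Z^2$ are taken in $\ell^\infty$. We write $\Lambda=\{1,\dots,L\}^2$, $d_x=\operatorname{dist}(x,\Lambda^c)$, $B_r(x)=\{y:|y-x|\le r\}$ and $B_r=B_r(o)$, where $o$ is the origin.

The two phases of the model are as follows.

**Theorem A** ([FS], [AHPS], [Lam]). *There exist $0<\beta_{\rm R}<\infty$ and a universal $c_0>0$ with the following property. The variance of $\phi_o$ under $\widehat\pi^0_{B_L}$ is bounded in $L$ if $\beta>\beta_{\rm R}$, and is at least $c_0\log L$ for all large $L$ if $\beta\le\beta_{\rm R}$.*

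A floor pushes the surface upward, to make room for downward fluctuations. This *entropic repulsion* is now understood in great detail for large $\beta$. The aim of this paper is to determine it in the whole rough phase $0<\beta\le\beta_{\rm R}$.

### 1.1. Previous work on the surface above a hard floor

**1.1.1. Low temperature.** The $h$ *level lines* are the loops of dual edges separating $\{\phi\ge h\}$ from $\{\phi<h\}$, with the splitting rule of [CL2]. An *up-loop* is a level line whose higher side is its inside.

Entropic repulsion for large $\beta$ was established by Bricmont, El Mellouki and Fröhlich [BEF]. Lubetzky, Martinelli and Sly [LMS] showed that the surface is a plateau at a height of order $\sqrt{\log L\log\log L}$. Chen and Lubetzky found Ferrari–Spohn limits for the top level lines [CL1], and then their Wulff-type limit shape [CL2]. The latter work also locates the side length $L_c^{(h)}$ at which a macroscopic $h$ level line emerges; it satisfies $\log L_c^{(h)}\sim2\pi\beta h^2/\log h$. For the Solid-On-Solid model see [CLMST, CMT]. All of these works use Peierls estimates or cluster expansions, which have no counterpart in the rough phase.

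**1.1.2. Real-valued heights.** Let $D\subset(0,1)^2$ be the closure of a Lipschitz domain. Put $D_L=LD\cap\mathbb Z^2$ and
$$\operatorname{cap}(D)=\inf\Big\{\int|\nabla u|^2:\ u\in C_c^\infty((0,1)^2),\ u=1\text{ near }D\Big\}.$$
In our normalization, the theorem of Bolthausen, Deuschel and Giacomin reads as follows.

**Theorem B** ([BDG]). *For the real-valued field with Hamiltonian (1.1) on $\Lambda$, and smooth $D$, the probability that $\phi\ge0$ on $D_L$ is $\exp(-(\frac1\pi\operatorname{cap}(D)+o(1))\log^2L)$. Conditionally on this event, the height in $D_L$ is $(2\sqrt{g_0}+o(1))\log L$, where $g_0=1/(4\pi\beta)$.*

**1.1.3. The rough phase.** Integer-valued surfaces are expected to behave like the real-valued one when they are rough; see Velenik's survey [Vel]. Wirth [Wir] showed that the floor-free maximum has order $\log L$ for small $\beta$. Bauerschmidt, Park and Rodriguez [BPR] proved a Gaussian scaling limit for small $\beta$, and a recent preprint [OAI] obtains Gaussian scaling limits throughout the rough phase.

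A scaling limit describes typical fluctuations of smooth averages. The floor acts on single sites, and respecting it is a large deviation. To our knowledge, neither the asymptotic height above the floor nor the asymptotic cost of a wall was known for any $\beta\le\beta_{\rm R}$.

### 1.2. Main results

The first theorem gives the height at every distance from the boundary.

**Theorem 1.1 (Height).** *Fix $0<\beta\le\beta_{\rm R}$. The limit*
$$g=\lim_{L\to\infty}\operatorname{Var}_{\widehat\pi^0_{B_L}}(\phi_o)/\log L$$
*exists and is positive. Set $\kappa=2\sqrt g$. For every $\varepsilon>0$ there exist $c,d_0>0$ such that, for all $L$ and all $x\in\Lambda$ with $d_x\ge d_0$,*
$$\pi^0_\Lambda\big(|\phi_x-\kappa\log d_x|>\varepsilon\log d_x\big)\le d_x^{-c}.$$
*Moreover, $\max_x\phi_x/\log L\to2\kappa$ in probability under $\pi_\Lambda^0$.*

The second theorem is the rough-phase counterpart of the shape and emergence results of [CL2].

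**Theorem 1.2 (Level lines).** *Fix $0<\beta\le\beta_{\rm R}$ and $\alpha,\varepsilon>0$. Let $h=\lceil\alpha\kappa\log L\rceil$ and $\phi\sim\pi^0_\Lambda$.*

1. *If $\alpha<1$, then with probability $1-o(1)$ some $h$ up-loop surrounds all sites with $d_x\ge L^{\alpha+\varepsilon}$. On the other hand, uniformly over $x$ with $d_x\le L^{\alpha-\varepsilon}$, the probability that some $h$ up-loop surrounds $x$ is $o(1)$.*
2. *If $\alpha>1$, there is $\delta>0$ such that, with probability $1-o(1)$, all level lines of height at least $h$ have diameter less than $L^{1-\delta}$.*

Thus every level below $(\kappa-\varepsilon)\log L$ has the full square as its limit shape, and a macroscopic level $h$ emerges at $\log L\sim h/\kappa$.

The third theorem gives the cost of the wall.

**Theorem 1.3 (Cost of the wall).** *Fix $0<\beta\le\beta_{\rm R}$, let $D\subset(0,1)^2$ be the closure of a Lipschitz domain, and let $\Omega=\{\phi\ge0\text{ on }D_L\}$. Then*
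$$\lim_{L\to\infty}\frac{\log\widehat\pi^0_\Lambda(\Omega)}{\log^2L}=-\frac1\pi\operatorname{cap}(D).$$
*Under $\widehat\pi^0_\Lambda(\cdot\mid\Omega)$ we have $\phi_x/\log L\to\kappa$ in probability, uniformly for $x/L$ in compact subsets of the interior of $D$.*

So integrality enters the height through $g$ alone, and it leaves no trace in the leading-order cost.

**Remark.** The height is discontinuous at the roughening point. By Theorem A, $\kappa\ge2\sqrt{c_0}$ for all $\beta\le\beta_{\rm R}$, whereas the surface has height $o(\log L)$ for all $\beta>\beta_{\rm R}$ (Remark 5.6). The critical effective temperature $8\pi$ of [OAI] would correspond to $g=1/\pi^2$, that is, to $\kappa(\beta_{\rm R})=2/\pi$. We have not checked that the constant defined there agrees with ours, and we do not use this.

### 1.3. Proof ideas

As in [BDG], the surface must rise until it clears its own downward spikes. For real heights this is proved by splitting the field into a harmonic part and an independent local field. The ℤGFF has no such decomposition, and most of the work lies in replacing it.

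*Laplace transforms.* The inequalities of Regev and Stephens-Davidowitz [RS], brought to height functions in [AHPS], bound a Laplace transform from below by a variance and from above by cutting the lattice into free boxes. Reflection positivity shows that the two bounds match (Section 3). Subadditive free-boundary quantities are familiar from homogenization [AKM], and spectral representations of this type appear in [ADC, DKLM]. Gaussian behavior in the rough phase is the subject of [OAI], and we claim no priority for it. We include a proof of the large-deviation form that we need.

*Shields.* If the heights on a circuit are at most $k$, then the field inside is dominated by $k$ plus a field with zero boundary values. We show that such circuits exist, with $k$ close to the local average, except with extremely small probability (Section 4). We can afford polynomial losses, so no Russo–Seymour–Welsh theory is needed.

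*The floor excludes low paths.* Suppose that a long path of height below $(\kappa-\varepsilon)\log L$ had polynomial probability. By monotonicity and FKG, copies of it could be glued into $\log L$ disjoint circuits. Inside each circuit, a spike hits the floor except with super-polynomially small probability. This outweighs the polynomial cost of lifting the whole region above the floor (Section 6).

*The cost of the wall.* A surface of prescribed macroscopic profile has probability $e^{-C\log^2L}$. We must therefore produce circuits with a failure probability smaller than this, for any $C$. A failure requires a long path that stays far from its local averages, and multiple reflections show that it pays separately in each block it crosses (Section 7).

### 1.4. Organization/Reader's guide

Section 2 collects the correlation inequalities and the geometric tools. Section 3 proves the Laplace transform estimate, and only Proposition 3.1 from it is used later. Section 4 rules out long high paths. Section 5 derives the floor-free estimates that we need in arbitrary domains. Theorems 1.1 and 1.2 are proved in Section 6, and Theorem 1.3 in Section 7.

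### 1.5. Open problems

Our results are sharp to leading order only. It would be interesting to find the second-order term of the height, especially at $\beta_{\rm R}$, and the width of the window in which level $h$ emerges. We also leave open the analogous theorems for the Solid-On-Solid model, where single-site spikes compete with Gaussian ones.

## 2. Preliminaries

Constants $c,C>0$ may depend on $\beta$ and on parameters that have been fixed. A *path* has nearest-neighbor steps, and a $*$-*path* may also step diagonally. We write $\partial U$ for the outer vertex boundary of $U$, and $\bar\phi_A$ for the average of $\phi$ on $A$.

### 2.1. Gaussians on lattices

For a discrete subgroup $\mathcal L\subset\mathbb R^n$, let $\eta\in\mathcal L$ have law proportional to $e^{-\beta\|\eta\|_2^2}$, and put $F_{\mathcal L}(\xi)=\log\mathbb E\,e^{\langle\xi,\eta\rangle}$.

**Lemma 2.1** ([RS]). *We have $\frac12\operatorname{Var}\langle\xi,\eta\rangle\le F_{\mathcal L}(\xi)\le\|\xi\|_2^2/(4\beta)$. If $\mathcal M\subset\mathcal L$ is a subgroup, then $F_{\mathcal M}\le F_{\mathcal L}$.*

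*Proof.* Let $f_{\mathcal L}(x)=\sum_{\eta\in\mathcal L}e^{-\beta\|\eta+x\|_2^2}/\sum_{\eta\in\mathcal L}e^{-\beta\|\eta\|_2^2}$. Completing the square gives $F_{\mathcal L}(\xi)=\|\xi\|_2^2/(4\beta)+\log f_{\mathcal L}(\xi/2\beta)$. Poisson summation gives $f_{\mathcal L}\le1$. By [RS, Cor. 2.2 and Prop. 4.3], whose proofs apply in any rank, $f_{\mathcal L}(x)^4\le f_{\mathcal L}(2x)$ and $f_{\mathcal M}\le f_{\mathcal L}$. The former yields $F_{\mathcal L}(\xi)\ge4^jF_{\mathcal L}(2^{-j}\xi)$, and we let $j\to\infty$. ∎

Orient the edges as $(x,x+e_j)$. For a finite edge set $E$, let $\mu_E$ be the law above on the lattice $\{\nabla\phi|_E:\phi\text{ integer-valued}\}$, and let $F_E$ be its log-Laplace transform. This is the ℤGFF with free boundary conditions. If $E$ is partitioned into sets $E_i$, its lattice is contained in the direct sum of theirs. Hence
$$F_E(\xi)\le\sum_iF_{E_i}(\xi|_{E_i}),\tag{2.1}$$
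and the same holds for variances.

In particular, for finitely supported $\xi$, the quantity $F_E(\xi)$ decreases as $E$ exhausts the lattice. The limit defines a gradient measure $\mu$, which is invariant under lattice isometries and under $\phi\mapsto-\phi$, and has the domain Markov property. Under $\mu$, heights are defined up to an additive integer, and our events will not depend on this integer.

Let $\theta$ be the reflection in a horizontal, vertical or diagonal line through sites. Then $\mu(f\,\overline{\theta f})\ge0$ whenever $f$ depends only on the gradients in one closed half-plane. This *reflection positivity* holds for $\mu_E$ on symmetric rectangles, by conditioning on the heights along the line, and it passes to the limit.

A *charge* is a finitely supported $v:\mathbb Z^2\to\mathbb R$ with sum zero. A *flow* for $v$ is a finitely supported $\xi$ such that $\langle\xi,\nabla\phi\rangle=\langle v,\phi\rangle$ for all $\phi$. Put $F(v)=\log\mu(e^{\langle v,\phi\rangle})$. Zero boundary conditions define a sublattice, so
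$$\log\widehat\pi_V^0(e^{\langle v,\phi\rangle})\le F(v)\qquad\text{for every finite }V.\tag{2.2}$$

Let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$, and let $\mathfrak a$ be the potential kernel, normalized by $\Delta\mathfrak a=\delta_o$. Then $\mathfrak a(x)=\frac1{2\pi}\log(1+|x|)+O(1)$ and $|\nabla\mathfrak a(x)|\le C/(1+|x|)$; see [LL]. Put
$$\mathcal E(v,w)=-\sum_{x,y}v(x)w(y)\mathfrak a(x-y),\qquad\mathcal E(v)=\mathcal E(v,v).$$
By Thomson's principle, $\mathcal E(v)$ is the infimum of $\|\xi\|_2^2$ over flows for $v$, and minimizing sequences converge in $\ell^2$ to $\xi_v=-\nabla\mathfrak a*v$. Thus, under $\mu$ and under every $\widehat\pi^0_V$,
$$\mathbb P(\langle v,\phi\rangle\ge M)\le e^{-\beta M^2/\mathcal E(v)}\qquad(M\ge0).\tag{2.3}$$

Energies will be computed from the following formula. If $m,m'$ are the uniform measures on squares with $r,r'\ge1$ sites per side and centers $x,x'$, then
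$$\sum_{y,y'}m(y)m'(y')\mathfrak a(y-y')=\tfrac1{2\pi}\log\max\{r,r',|x-x'|\}+O(1).\tag{2.4}$$

### 2.2. Monotonicity

The ℤGFF, with any boundary values and with a floor on any set of sites, satisfies the FKG inequality. It is stochastically increasing in the boundary values and in the floor. In particular, $\pi^0_V$ is increasing in $V$. Without a floor we have the following known substitute (see [LO]).

**Lemma 2.2.** *Under $\widehat\pi^0_V$, the field $|\phi|$ satisfies FKG and is stochastically increasing in $V$. For each finite $S$, the probability $\widehat\pi^0_V(\phi\ge1\text{ on }S)$ is increasing in $V$.*

*Proof.* The law of $n=|\phi|$ is a product of single-site weights times $Z(n)$, the partition function of the Ising model with couplings $2\beta n_xn_y$. The Griffiths inequalities give $\partial_{n_x}\partial_{n_y}\log Z\ge0$ for $x\ne y$, which is the FKG lattice condition. Shrinking $V$ amounts to conditioning on a decreasing event for $n$. Finally,
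$$\mathbb P(\phi\ge1\text{ on }S\mid n)=\mathbf 1_{\{n\ge1\text{ on }S\}}\Big\langle\prod_{x\in S}\frac{1+\sigma_x}2\Big\rangle_n$$
is increasing in $n$, again by Griffiths. ∎

### 2.3. Shields and gluing

Let $A\subset B$ be finite sets. We say that $A$ is *shielded from above at level $k$ in $B$* if there is a set $U$ with $A\subset U\subset B$ and $\phi\le k$ on $\partial U$. Shielding *from below* means $\phi\ge k$ on $\partial U$. Given $k$, these events depend only on the heights off $A$. We record three facts, each of which has a mirror version.

**(S1)** If $A$ is not shielded from above, then a path with $\phi>k$ joins $\partial A$ to $B^c$, and it lies in $B\setminus A$ apart from its last site. Indeed, otherwise we obtain a valid $U$ by adding to $A$ the clusters of $\{\phi>k\}\setminus A$ that meet $\partial A$.

**(S2)** If $B$ is a box, a closed $*$-path in $B\setminus A$ that has $\phi\le k$ and winds around $A$ provides a shield. Take $U$ to be the set of sites off the path with nonzero winding number.

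**(S3)** Suppose that $k$ is determined by the heights off $B$. Let $U$ be the largest subset of $B$ with $\phi\le k$ on $\partial U$; it exists because this property is closed under unions. The event $\{U=U_0\}$ depends only on the heights off $U_0$. So, given $U$ and the heights off $U$, the field $\phi-k$ on $U$ is dominated by $\widehat\pi^0_U$ if there is no floor. For a shield from below, $\phi-k$ dominates $\widehat\pi^0_U$, with or without a floor. Several disjoint, non-adjacent sets $B$ can be explored at once, and the remaining fields are then conditionally independent.

Now suppose that some sites are *marked*. For $|y|=r$, let $E_y$ be the event that a marked $*$-path in $B_r$ joins $o$ to $y$.

**Lemma 2.3.** *There are 32 lattice isometries $\iota_j$, with $|\iota_j(o)|=4r$, such that on $\bigcap_j\iota_jE_y$ some marked closed $*$-path in $B_{5r}\setminus B_{2r}$ winds around $B_{2r}$.*

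*Proof.* We may assume that $y_1=r$. The event $E_y$ and its mirror image in $\{x_1=r\}$ join $o$ to $(2r,0)$, within distance $r$ of the segment between these points. Place copies of this pair along the 16 segments of length $2r$ that make up the boundary of $[-4r,4r]^2$. ∎

## 3. Laplace transforms at every temperature

The goal of this section is the following estimate.

**Proposition 3.1.** *For every $\beta>0$ there is $a\in[0,1/(2\beta)]$ such that, for every $\varepsilon>0$ and every charge $v$,*
$$\Big|F(v)-\frac a2\mathcal E(v)\Big|\le\varepsilon\,\mathcal E(v)+C_\varepsilon\big(\|v\|_{4/3}^2+\|v\|_{4/3}^4\big).$$

### 3.1. The spectral density

For complex $\xi$, put $Q_E(\xi)=\mu_E\big(|\sum_{e\in E}\xi(e)\nabla\phi(e)|^2\big)$. This is subadditive in $E$, and is at most $\|\xi|_E\|_2^2/(2\beta)$. For a rectangle $R$ with sides parallel to the axes or to the diagonals, $Q_R$ refers to the edges with both ends in $R$.

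Call $\xi$ a *wave* of frequency $\omega$ if $\xi(e+z)=e^{i\omega\cdot z}\xi(e)$ for all $z\in2\mathbb Z^2$. Pack a large rectangle $R$ with translates of a rectangle $R_0$ by vectors in $2\mathbb Z^2$, and treat the leftover edges one at a time. This gives
$$\limsup_R\frac{Q_R(\xi)}{|R|}\le\frac{Q_{R_0}(\xi)}{|R_0|}+\epsilon(R_0)\|\xi\|_\infty^2,\tag{3.1}$$
where both sides of $R$ tend to infinity, and $\epsilon(R_0)\to0$ as both sides of $R_0$ do. Hence $\sigma(\xi)=\lim_RQ_R(\xi)/|R|$ exists and does not depend on the shape of $R$. Its square root is a seminorm on the waves of a given frequency. Bounded changes to $\xi$ on $O(\text{perimeter})$ edges of $R$ do not affect the limit.

For $b\in\mathbb C^2$, let $\xi_{\omega,b}(x,x+e_j)=b_je^{i\omega\cdot x}$ and $\sigma(\omega,b)=\sigma(\xi_{\omega,b})$. Define
$$a=\sigma(0,e_1).$$
By lattice symmetry, $\sigma(0,b)=a|b|^2$. In this section, $|b|$ and $|\omega|$ denote Euclidean norms.

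Let $\mathsf d(\omega)=(e^{-i\omega_1}-1,e^{-i\omega_2}-1)$. The circulation of $\nabla\phi$ around each face is zero. Summing this against $e^{i\omega\cdot x}$ shows that $b=(-\mathsf d_2,\mathsf d_1)$ contributes only boundary terms, so it is a null vector of $\sigma(\omega,\cdot)$. Therefore, for $\omega\in[-\pi,\pi]^2\setminus\{0\}$,
$$\sigma(\omega,b)=G(\omega)\,|b_1\mathsf d_1+b_2\mathsf d_2|^2\qquad\text{with}\quad0\le|\mathsf d|^2G\le1/(2\beta).$$
Since $Q_{R_0}(\xi_{\omega,b})$ is continuous in $\omega$, (3.1) gives
$$\limsup_{\omega\to0}|\omega|^2G(\omega)\le a.\tag{3.2}$$

We claim that $G$ is the spectral density of $\mu$. Let $\xi$ be a flow for $v$, and let $\hat\xi(\omega)=\sum_x\xi(x)e^{-i\omega\cdot x}\in\mathbb C^2$. By Parseval's identity, with normalized Lebesgue measure on $[-\pi,\pi]^2$,
$$\frac1{|R|}\sum_{z\in\mathbb Z^2}Q_R(\xi(\cdot-z))=\int\frac{Q_R(\xi_{\omega,\hat\xi(\omega)})}{|R|}\,d\omega.$$
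The left side tends to $\operatorname{Var}_\mu\langle v,\phi\rangle$, by the monotone convergence that defines $\mu$. Apply dominated convergence on the right, and use $\hat v=\hat\xi_1\mathsf d_1+\hat\xi_2\mathsf d_2$. We obtain
$$\operatorname{Var}_\mu\langle v,\phi\rangle=\int G\,|\hat v|^2,\qquad\text{while}\qquad\mathcal E(v)=\int\frac{|\hat v|^2}{|\mathsf d|^2}.\tag{3.3}$$

### 3.2. Matching lower bound via reflection positivity

Let $(\tau,\tau')$ be $((1,0),(0,1))$ or $((1,-1),(1,1))$. Let $\sigma_\tau(p,q)$ be the value of $\sigma$ on the wave that represents the formal sum
$$\sum_{n,j}e^{i(pn+qj)}\big(\phi_{(n+1)\tau+j\tau'}-\phi_{n\tau+j\tau'}\big).$$
Put $s(p)=2-2\cos p$.

**Lemma 3.2.** *Fix $q$. For $0<p<\pi$ we have $\sigma_\tau(p,q)\ge\sigma_\tau(0,q)$, and $s(p)/\sigma_\tau(p,q)\in(0,\infty]$ is a concave function of $s(p)$.*

*Proof.* Work in the rectangle with corners $\pm N\tau\pm W\tau'$, and let
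$$Y_n=\sum_{|j|\le W}e^{iqj}\big(\phi_{(n+1)\tau+j\tau'}-\phi_{n\tau+j\tau'}\big).$$
Fix $W$. The heights on the lines $n\tau+\mathbb Z\tau'$, taken modulo constants, form a Markov chain in $n$. Its transfer operator on $\ell^2(\mathbb Z^{2W+1}/\mathbb Z)$ is symmetric and Hilbert–Schmidt, with strictly positive entries, so it has a spectral gap.

Since $Y_n$ is odd in $\phi$, it follows that $|\mathbb E\,Y_n\overline{Y_m}|\le C_We^{-c_W|n-m|}$ uniformly in $N$. Away from the ends, these covariances converge to a function $c(n-m)$, which is real and even by reflection symmetry. Thus
$$\frac1{2N}\mathbb E\Big|\sum_ne^{ipn}Y_n\Big|^2\longrightarrow f_W(p):=\sum_nc(n)e^{ipn},$$
and $\sigma_\tau(p,q)$ is a fixed multiple of $\lim_Wf_W(p)/W$.

The reflection in $\mathbb R\tau'$ maps $Y_n$ to $-Y_{-n-1}$. By reflection positivity, the matrix $(-c(n+m+1))_{n,m\ge0}$ is positive semidefinite. Hamburger's theorem gives $-c(n+1)=\int\lambda^n\nu(d\lambda)$ for a positive measure $\nu$, and the exponential decay confines $\nu$ to a compact subset of $(-1,1)$. Summing the geometric series, with $s=s(p)$,
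$$f_W(p)=f_W(0)+s\int\frac{1+\lambda}{1-\lambda}\cdot\frac{\nu(d\lambda)}{(1-\lambda)^2+\lambda s}.$$

So $f_W(p)\ge f_W(0)\ge0$. Moreover, $f_W/s$ has the form $\int dm/\ell$, where $m$ is a positive measure on affine functions $\ell$ of $s$ that are positive on $(0,4)$. Its reciprocal equals $\inf\{\int\ell u^2dm:\int u\,dm=1\}$, which is concave in $s$. Both properties survive the limit $W\to\infty$. ∎

**Lemma 3.3.** *We have $|\omega|^2G(\omega)\to a$ as $\omega\to0$ with $|\omega_1|\ne|\omega_2|$.*

*Proof.* By (3.2), we may assume that $a>0$. Lemma 3.2 with $\tau=(1,0)$ and $q=0$ gives
$$s(p)\,G(p,0)\ge a.\tag{3.4}$$

Now take $\tau=(1,-1)$, $p=\omega_1-\omega_2$ and $q=\omega_1+\omega_2$, so that $|\omega|^2=(p^2+q^2)/2$. The corresponding wave is
$$\tfrac12e^{i\omega_2}(\xi_{\omega,b}-\xi_{\omega+(\pi,\pi),b}),\qquad b=(1,-1).$$
At both frequencies, $|\mathsf d_1-\mathsf d_2|^2=s(p)$. Put $\widetilde G=4\sigma_\tau(p,q)/s(p)$. By the triangle inequality, for small $\omega$,
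$$\big|\widetilde G^{1/2}-G(\omega)^{1/2}\big|\le G(\omega+(\pi,\pi))^{1/2}\le C.$$
Hence $|\omega|^2(\widetilde G-G)\to0$.

Fix a small $q>0$, and let $H(p)=1/\widetilde G$. This is concave as a function of $s(p)$. By (3.2) and (3.4), as $q\to0$,
$$H(2q)\ge(1-o(1))\frac{5q^2}{2a},\qquad H(q)\le(1+o(1))\frac{q^2}a.$$
For $0<p\le q$, write $s(q)=ts(p)+(1-t)s(2q)$. Then $t\ge\frac34-o(1)$ and $q^2=tp^2+4(1-t)q^2+o(q^2)$. By concavity,
$$tH(p)\le H(q)-(1-t)H(2q)\le t\,\frac{p^2+q^2}{2a}+o(q^2).$$
So $|\omega|^2G(\omega)\ge a-o(1)$, uniformly on the sector $\omega_1>\omega_2\ge0$. Lattice symmetry and (3.2) finish the proof. ∎

### 3.3. Proof of Proposition 3.1

By Lemma 2.1, Lemma 3.3 and (3.3),
$$F(v)\ge\tfrac12\int G|\hat v|^2\ge\tfrac{a-\varepsilon}2\mathcal E(v)-C_\varepsilon\|v\|_2^2.$$
Since $\|v\|_2\le\|v\|_{4/3}$, this is the required lower bound.

For the upper bound, let $E$ consist of the edges $(x,x+e_j)$ with $x\in\{0,\dots,\ell-1\}^2$. The translates of $E$ by $\ell\mathbb Z^2$ partition the edges. Fix $\ell$ so large that $Q_E(b)\le(a+\varepsilon)\ell^2|b|^2$ for all constant fields $b\in\mathbb R^2$.

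The function $F_E$ is smooth, even and at most quadratic in growth, so $F_E(\xi)\le\frac12Q_E(\xi)+C_\ell\|\xi\|_4^4$. Compare $\xi$ with its mean over the cell, using the Poincaré inequality, and sum over the cells using (2.1). After adjusting $\varepsilon$, every flow $\xi$ for $v$ satisfies
$$F(v)\le\big(\tfrac a2+\varepsilon\big)\|\xi\|_2^2+C_\varepsilon\big(\|\nabla\xi\|_2^2+\|\xi\|_4^4\big).$$

The right side is continuous on $\ell^2$, so we may substitute $\xi=\xi_v$. Then $\|\xi_v\|_2^2=\mathcal E(v)$ and $\|\nabla\xi_v\|_2=\|v\|_2$. Finally, $\|\xi_v\|_4\le C\|v\|_{4/3}$ by the discrete Hardy–Littlewood–Sobolev inequality. ∎

From now on we *define*
$$g=a/(2\pi),\qquad\kappa=2\sqrt g.$$
Proposition 5.5 will show that this agrees with the definition in Theorem 1.1.

## 4. Long high paths are unlikely

### 4.1. The infinite-volume measure

Fix $r\ge2$ and $M\ge0$. The *block* $[0,r]\times[0,2r]$ contains the square $Q=[0,r]^2$ and the *reference square* $Q'=[1,r-1]\times[r+1,2r-1]$. Let $\mathcal I$ be the event that $Q$ is crossed from left to right by a path on which $\phi\ge\bar\phi_{Q'}+M$.

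**Proposition 4.1.** *Let $\iota_1,\dots,\iota_n$ be lattice isometries. Suppose that the images of the block have disjoint projections on one of the coordinate axes. Then*
$$\mu\Big(\bigcap_j\iota_j\mathcal I\Big)\le\big(Cr^4e^{-\beta M^2/8}\big)^n+Cne^{-r}.$$

*Proof.* **Step 1** (*Multiple reflections*; cf. [GJ, §10.5]). Let $\mathcal J$ be an event determined by the gradients in a rectangle. Repeated reflection in the sides tiles the plane with copies of $\mathcal J$. Let $z_{m,m'}(\mathcal J)$ be the largest probability that all copies occur in an array of $m$ columns and $m'$ rows. We claim that if the rectangles of $\mathcal J^1,\dots,\mathcal J^n$ have disjoint horizontal projections, then
$$\mu\Big(\bigcap_j\mathcal J^j\Big)\le\prod_j\limsup_{m\to\infty}z_{m,1}(\mathcal J^j)^{1/m}.\tag{4.1}$$
The same then holds with the axes exchanged.

On bounded local functions of the gradients in $\{x_1\ge0\}$, consider the semi-inner product $(f,f')=\mu(\theta f\cdot f')$, where $\theta$ is the reflection in $\{x_1=0\}$. If the rectangle of $\mathcal J$ projects onto $[0,w]$, let $Tf$ be $\mathbf 1_{\mathcal J}$ times the shift of $f$ by $we_1$. The adjoint $T^*$ is defined in the same way from the mirror image of $\mathcal J$.

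If $(f,f)\le1$ and $m$ is a power of 2, iterated Cauchy–Schwarz gives
$$(Tf,Tf)\le(f,(T^*T)^mf)^{1/m}\le\big(\|f\|_\infty^2z_{2m,1}(\mathcal J)\big)^{1/m}.$$
So $\|T\|\le\limsup_m z_{m,1}(\mathcal J)^{1/m}$. In particular, shifts are contractions. The left side of (4.1) equals $(1,T'1)$, where $T'$ is a product of the $n$ operators and of shifts. This proves (4.1).

**Step 2** (*Tying the levels together*). By (2.3), the oscillation of $\phi$ on the block exceeds $r$ with probability at most $Ce^{-r}$. Outside this event, $\mathcal I$ is covered by $Cr^4$ events $\mathcal J$ of the following form. Specify one site on each vertical side of $Q$, and integers $t,t'\in[-r,r]$. With $k=\phi_o+t$, the event $\mathcal J$ requires that:

- $\phi_{(r,2r)}=\phi_o+t'$;
- the two sites are joined by a path in $Q$ with $\phi\ge k$;
- $\bar\phi_{Q'}\le k-M$, and $\phi\ge k-r$ on the whole block.

**Step 3** (*The cost of an array*). We claim that
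$$z_{m,m'}(\mathcal J)\le\big(C_re^{-\beta mM^2/4}\big)^{\lfloor(m'-1)/2\rfloor},\tag{4.2}$$
where $C_r$ does not depend on $m$ or $m'$.

Adjacent blocks share an image of $o$ or of $(r,2r)$. So, on the array event, all copies have the same level $k$, and this level is determined by one height on the boundary of the array. The crossings in each row join into a single crossing. The rows pair up into at least $\lfloor(m'-1)/2\rfloor$ bands of size $mr\times4r$. Each band has a crossing with $\phi\ge k$ in its bottom quarter, another in its top quarter, and $2m$ reference squares between them.

In each band, let $U$ be the largest subset of the interior such that $\phi\ge k$ at all sites of $\partial U$ off the two vertical sides. On the array event, $U$ contains the reference squares, and $\phi\ge k-r$ on the vertical sides. As in (S3), condition on these sets and on the heights off them. The bands are then independent. In each of them, $\phi-k$ dominates the field with boundary value $-r$ on the vertical sides and $0$ elsewhere.

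This last law is $\widehat\pi^0_U$ tilted by $e^Y$, where $Y=-2\beta r\sum\phi_x$ and the sum is over the at most $8r$ edges from a site $x\in U$ to a vertical side. Jensen's inequality and Lemma 2.1 give $\widehat\pi^0_U(e^Y)\ge1$ and $\widehat\pi^0_U(e^{2Y})\le C_r^2$.

Let $S$ be the sum of the $2m$ reference averages. Sending the mass of each reference square vertically to the nearer horizontal side of the band gives a flow of energy at most $8m$. By (2.3),
$$\widehat\pi^0_U(S\le-2mM)\le e^{-\beta mM^2/2}.$$
Cauchy–Schwarz now gives (4.2).

**Step 4** (*Conclusion*). Put $\zeta=e^{-\beta M^2/8}$. Apply (4.1) with $n=1$ to a row, and then to a column. By (4.2),
$$z_{m,1}\le\limsup_{m'}z_{m,m'}^{1/m'}\le C_r^{1/2}\zeta^m,\qquad z_{1,m'}\le\limsup_mz_{m,m'}^{1/m}\le\zeta^{m'-2}.$$
So every isometric image of $\mathcal J$ contributes at most $\zeta$ to (4.1). It remains to sum over the choices in Step 2. ∎

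Let $X_R$ be the average of $\phi$ on $B_R((5R,0))$. It is determined by the heights off $B_{2R}$.

**Corollary 4.2.** *With $\mu$-probability at least $1-CR^6(e^{-cM^2}+e^{-R})$, the box $B_R$ is shielded in $B_{2R}$ from above at level $X_R+M$, and from below at level $X_R-M$.*

*Proof.* If the first shield is missing, (S1) gives a path in $B_{2R+1}$ of diameter at least $R$ with $\phi>X_R+M$. Its shortest initial segment of diameter $R$ crosses a square of side $R$. There are $O(R^2)$ possible blocks. By (2.3) and (2.4), each reference average is within $M/2$ of $X_R$, except with probability $2e^{-cM^2}$. Apply Proposition 4.1 with $n=1$ and $M/2$. The second shield is symmetric. ∎

### 4.2. Zero boundary conditions

**Lemma 4.3.** *Let $V\subset B_R$, $1\le r\le R$ and $M\ge1$. Under $\widehat\pi^0_V$, the probability that some $*$-path of diameter at least $r$ has $|\phi|\ge M$ is at most $CR^4\exp(-cM^2/\log(2R/r))$.*

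*Proof.* Mark the sites with $|\phi|\ge M$. Fix $x\in V$ and $|y|=r$, and let $p=\widehat\pi^0_V(x+E_y)$. Put $V'=B_{7R}$. By Lemma 2.2, each of the events $\iota_jE_y$ in Lemma 2.3 has $\widehat\pi^0_{V'}$-probability at least $p$. By FKG for $|\phi|$, the closed $*$-path of that lemma exists with probability at least $p^{32}$.

If $\phi$ changes sign along it, two $*$-adjacent heights differ by at least $2M$. This has probability at most $CR^2e^{-cM^2}$.

Otherwise, by (S2), $B_{2r}$ is shielded from below at level $M$ or from above at level $-M$. By (S3) and symmetry, this has probability at most $4\widehat\pi^0_{V'}(\bar\phi_{B_r}\ge M)$. Compare $B_r$ with a square of side $R$ lying just outside $V'$. Then (2.3) and (2.4) bound this probability by $4\exp(-cM^2/\log(2R/r))$.

Take the 32nd root, and sum over the $O(R^3)$ pairs $(x,y)$. ∎

## 5. Spikes and lifts without a floor

Shields have random shapes, so the estimates below must be uniform in the domain.

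Apply (2.2) and Proposition 3.1 to $t(\delta_x-m)$, where $m$ is uniform on a box outside $V$. If $V$ misses some box $B_s(z)$ with $|z-x|\le5s$, then for fixed $t$,
$$\log\widehat\pi^0_V(e^{t\phi_x})\le\big(\tfrac12gt^2+o(1)\big)\log s\qquad(s\to\infty),\tag{5.1}$$
uniformly in $V$ and $x$. By Lemma 2.1, it follows that
$$\operatorname{Var}_{\widehat\pi^0_{B_L}}(\phi_o)\le(g+o(1))\log L.\tag{5.2}$$
So $g>0$ whenever $\beta\le\beta_{\rm R}$, by Theorem A. **From here on we assume only that $g>0$.**

### 5.1. Spikes

**Lemma 5.1.** *In the setting of (5.1), for fixed $\gamma>0$,*
$$\widehat\pi^0_V(\phi_x\ge\gamma\log s)\le s^{-\gamma^2/(2g)+o(1)}.$$
*Consequently, for fixed $\gamma>\kappa$ and uniformly over $V\subset B_R$, we have $\widehat\pi^0_V(\max|\phi|\le\gamma\log R)\to1$.*

*Proof.* Use (5.1) with $t=\gamma/g$. For the second claim take a union bound, noting that $\kappa^2/(2g)=2$. ∎

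The next proof is the multi-scale second moment method, as in [BDG].

**Lemma 5.2.** *Fix $\gamma<\kappa$ and $\delta>0$. For large $R$ and all finite $V\supset B_{2R}$,*
$$\widehat\pi^0_V\big(\max\nolimits_{B_R}\phi\ge\gamma\log R\big)\ge R^{-\delta}.$$

*Proof.* We first work under $\mu$. Fix an integer $K>2/\delta$. Let $r_j=\lfloor R^{1-j/K}\rfloor$ for $0\le j<K$, and $r_K=0$. Define
$$Y_x^j=\bar\phi_{B_{r_j}(x)}-\bar\phi_{B_{r_{j-1}}(x)}\qquad(1\le j\le K).$$
By (2.4), the charge of $Y_x^j$ has energy $\frac1{2\pi K}\log R+O(1)$. The charges of $Y_x^j$ and $Y_y^{j'}$ have mutual energy $O(1)$ if $j\ne j'$, and also if $j=j'$ and $|x-y|\ge r_{j-1}$.

Suppose that $|x-y|\ge r_i$. Proposition 3.1 shows that the $2K-i$ variables $Y_x^1,\dots,Y_x^K,Y_y^{i+1},\dots,Y_y^K$ have joint log-Laplace transform
$$\big(\tfrac g{2K}\|t\|_2^2+o(1)\big)\log R$$
at each fixed vector $t$, uniformly in $x$ and $y$.

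Let $A_x$ be the event that $Y_x^j\ge(\kappa/K)\log R$ for all $j$. The Gärtner–Ellis theorem [DZ] and the exponential Chebyshev inequality give
$$\mu(A_x)=R^{-2+o(1)},\qquad\mu(A_x\cap A_y)\le R^{-4+2i/K+o(1)}.$$
The number of pairs in $B_R$ for which $i$ is the least index with $|x-y|\ge r_i$ is $O(R^{4-2(i-1)/K})$. So $N=\sum_{x\in B_R}\mathbf 1_{A_x}$ has first moment $R^{o(1)}$ and second moment at most $R^{2/K+o(1)}$. Hence $\mu(N\ge1)\ge R^{-2/K-o(1)}$.

Put $M=(\log R)^{2/3}$. By Corollary 4.2 and (2.3), the following hold outside an event of super-polynomially small probability: $B_R$ is shielded from above at level $X_R+M$ in $B_{2R}$, and $\bar\phi_{B_R(x)}\ge X_R-M$ for all $x\in B_R$. If moreover $A_x$ occurs, then $\phi_x\ge X_R-M+\kappa\log R$.

By (S3), some $U\subset B_{2R}$ therefore satisfies
$$\widehat\pi^0_U\big(\max\nolimits_{B_R}\phi\ge\kappa\log R-2M\big)\ge R^{-2/K-o(1)}.$$
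Lemma 2.2 transfers this bound to $\max_{B_R}|\phi|$ under $\widehat\pi^0_V$. Removing the absolute value costs a factor of 2. ∎

We amplify this by repeated trials, as in [Wir].

**Proposition 5.3.** *Fix $\gamma<\kappa$ and $A>0$. For large $R$ and all $B_R\subset V\subset B_{3R}$,*
$$\widehat\pi^0_V\big(\max\nolimits_{B_R}\phi\le\gamma\log R\big)\le R^{-A}.$$

*Proof.* Fix $\gamma'\in(\gamma,\kappa)$, and put $M=\frac12(\gamma'-\gamma)\log R$ and $r=\lfloor R^{1-\delta}\rfloor$. Choose $\delta$ so small that $\gamma'\log r-M>\gamma\log R$, and that the bound in Lemma 4.3 is at most $R^{-A-1}$.

Place $cR^{2\delta}$ disjoint, non-adjacent boxes $B_{4r}(z_i)$ in $B_R$. By (S1) and Lemma 4.3, except with probability $R^{-A-1}$, every $B_{2r}(z_i)$ is shielded from below at level $-M$ in $B_{4r}(z_i)$. By (S3) and Lemma 5.2, each box then contains a height above $\gamma\log R$ with conditional probability at least $R^{-\delta}$, independently of the other boxes. They all fail with probability at most $\exp(-cR^\delta)$. ∎

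### 5.2. Lifts

**Lemma 5.4.** *Fix $\delta\in(0,1)$ and put $r=\lfloor R^{1-\delta}\rfloor$. There is $C$ such that, for large $R$ and all finite $V\supset B_{2R}$,*
$$\widehat\pi^0_V(\phi\ge1\text{ on }B_r)\ge R^{-C}.$$

*Proof.* Put $T=2\kappa\log R$. The charge of $X_r-X_R$ has energy $\frac\delta{2\pi}\log R+O(1)$. By Proposition 3.1 and the Gärtner–Ellis theorem, $\mu(X_r-X_R\ge4T)\ge R^{-C_1}$ for some $C_1$.

By Corollary 4.2, with probability at least $\frac12R^{-C_1}$ this event occurs together with two shields. The box $B_R$ is shielded from above at level $X_R+T$ in $B_{2R}$, and $B_r$ is shielded from below at level $X_r-T$ in $B_{2r}$.

Apply (S3) to the inner shield. By Lemma 5.1, with conditional probability at least $\frac12$ we have $\phi\ge X_r-2T\ge X_R+2T$ on $B_r$. Now apply (S3) to the outer shield. It gives some $U\subset B_{2R}$ with $\widehat\pi^0_U(\phi\ge T\text{ on }B_r)\ge\frac14R^{-C_1}$. Lemma 2.2 concludes the proof. ∎

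### 5.3. Identification of the constant

**Proposition 5.5.** *We have $\operatorname{Var}_{\widehat\pi^0_{B_L}}(\phi_o)=(g+o(1))\log L$.*

*Proof.* By (5.2) and monotonicity in the domain, it suffices to prove the lower bound for $L=3R$. Fix a small $\delta>0$, and put $r=\lfloor R^{1-\delta}\rfloor$. Let $M=C_0\sqrt{\log R}$, with $C_0$ so large that the errors in Corollary 4.2 at scales $r$ and $R$ tend to zero.

By Proposition 3.1, $(X_r-X_R)/\sqrt{\log R}$ converges under $\mu$ to a nondegenerate Gaussian. Put $k=\lfloor X_R+M\rfloor$. With probability at least some $c_1=c_1(\delta)>0$, we then have two shields at level $k$: one from above for $B_R$ in $B_{2R}$, and one from below for $B_r$ in $B_{2r}$.

We use the sign clusters of $\psi=\phi-k$, as in [Lup, Lam]. Given $\phi$, open each edge $xy$ with $\psi_x\psi_y>0$ independently, with probability $1-e^{-4\beta\psi_x\psi_y}$. All other edges are closed. Let $W$ be the set of sites in $B_{2R}$ that are not joined to $B_{2R}^c$ by open edges. The sign of $\psi$ is constant and nonzero along an open path, so such a path cannot cross both shields. Hence $\mathcal S=\{W\supset B_r\}$ has probability at least $c_1$.

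A closed edge has weight $e^{-\beta(|\psi_x|+|\psi_y|)^2}$. So, given $W$ and the heights off $W$, the law of $\psi|_W$ is $\widehat\pi^0_W$ tilted by a decreasing function of $|\psi|$. By Lemma 2.2,
$$\mathbb E[\psi_x^2\mid\mathcal S]\le\operatorname{Var}_{\widehat\pi^0_{B_{3R}}}(\phi_o)\qquad(x\in B_r).\tag{5.3}$$

Fix $N$, and let $x_i=(i\lfloor r/N\rfloor,0)$ for $1\le i\le N$. By (2.4) and Proposition 3.1, the variables $(\phi_{x_i}-X_r)/\sqrt{\log R}$ converge jointly to independent Gaussians of variance $g(1-\delta)$. Choose $N$ so large that, for large $R$, their empirical variance is at least $g(1-2\delta)$ except with probability $\delta c_1$.

This empirical variance is at most $(N\log R)^{-1}\sum_i\psi_{x_i}^2$. By (5.3), the variance in question is therefore at least $g(1-2\delta)(1-\delta)\log R$. Let $\delta\to0$. ∎

**Remark 5.6.** By Proposition 5.5 and Theorem A, $g=0$ for $\beta>\beta_{\rm R}$. In that case (5.1) gives $\max|\phi|=o(\log L)$ in probability under $\widehat\pi^0_\Lambda$. The comparison (6.2) below then gives the same under $\pi^0_\Lambda$.

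## 6. The surface above the floor

In this section we prove Theorems 1.1 and 1.2.

### 6.1. The floor excludes low paths

**Proposition 6.1.** *Fix $0<\gamma<\kappa$, a sufficiently small $\delta>0$, and $A>0$. Put $r=\lfloor d^{1-\delta}\rfloor$. For large $d$ and all finite $V\supset B_d(x)$,*
$$\pi^0_V\big(\text{some $*$-path from $x$ with $\phi\le\gamma\log d$ reaches distance $r$ from $x$}\big)\le d^{-A}.$$

*Proof.* Fix $\gamma'\in(\gamma,\kappa)$, and let $\delta$ satisfy $\gamma<\gamma'(1-\delta)$. Put $h=\gamma\log d$, and mark the sites with $\phi\le h$. Fix $|y|=r$, and let $p=\pi^0_V(x+E_y)$. Define
$$R=\lfloor d/4\rfloor,\qquad\rho=\lfloor R^{1-\delta/2}\rfloor,\qquad\nu=\widehat\pi^0_{B_{2R}}(\,\cdot\mid\phi\ge0\text{ on }B_\rho).$$
By Lemma 5.4, the conditioning event has probability at least $R^{-C}$.

Let $\iota$ be a lattice isometry with $\iota(o)\in B_\rho$. Then $B_{2R}\subset\iota(B_d)$. Since $E_y$ is decreasing, monotonicity in the domain and in the floor gives
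$$p\le\pi^0_{B_d}(E_y)\le\pi^0_{B_{2R}}(\iota E_y)\le\nu(\iota E_y).$$

Place $n=\lceil\log d\rceil$ disjoint, non-adjacent boxes $B_{5r}(z_i)$ in $B_\rho$. Let $\mathcal S$ be the event that every $B_{2r}(z_i)$ is shielded from above at level $h$ in $B_{5r}(z_i)$. By Lemma 2.3, (S2) and FKG for $\nu$,
$$\nu(\mathcal S)\ge p^{32n}.$$

On the other hand, applying (S3) under $\widehat\pi^0_{B_{2R}}$,
$$\nu(\mathcal S)\le R^C\,\widehat\pi^0_{B_{2R}}\big(\mathcal S,\ \phi\ge0\text{ on }B_\rho\big)\le R^C\max_{B_{2r}\subset U\subset B_{5r}}\widehat\pi^0_U\big(\min\nolimits_{B_{2r}}\phi\ge-h\big)^n.$$
Since $h\le\gamma'\log(2r)$, Proposition 5.3 shows that the probability on the right is at most $d^{-A'}$, for any fixed $A'$ and large $d$. Also $R^{C/n}\le e^C$. Hence $p^{32}\le e^Cd^{-A'}$. Take $A'$ large, and sum over the $8r$ choices of $y$. ∎

By (S1) and a union bound, Proposition 6.1 has the following consequence. If $V\supset B_{2d}(x)$, then for any fixed $A$ and large $d$,
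$$\pi^0_V\big(B_r(x)\text{ is shielded from below at level }\gamma\log d\text{ in }B_{2r}(x)\big)\ge1-d^{-A}.\tag{6.1}$$

### 6.2. The cost of the floor for a raised boundary

**Lemma 6.2.** *Fix $\varepsilon>0$, and put $H=\lceil(\kappa+\varepsilon)\log d\rceil$. There is $C$ such that, for large $d$ and all $L$,*
$$\widehat\pi^0_\Lambda(\phi\ge-H)\ge e^{-CL/d}.$$

*Proof.* Choose $\delta>0$ with $\gamma:=(\kappa+\varepsilon)/(1+2\delta)>\kappa$, and put $s_0=\lceil d^{1+\delta}\rceil$. We cover the event by increasing events and use FKG.

At most $4Ls_0$ sites have $d_y\le s_0$. Since $H\ge\gamma\log s_0$, Lemma 5.1 shows that each has $\phi_y<-H$ with probability at most $s_0^{-2}$. These sites contribute a factor of at least $e^{-8L/s_0}$.

Next choose $\delta'>0$ with $(1+\delta)(1-3\delta')\ge1$. For $s=2^js_0$, $j\ge0$, put $R=\lfloor s/2\rfloor$ and $\rho=\lfloor R^{1-\delta'}\rfloor$. The shell $\{s<d_y\le2s\}$ can be covered by $O(Ls/\rho^2)$ boxes $B_\rho(z)$ centered in it. Each center satisfies $B_{2R}(z)\subset\Lambda$. By Lemma 5.4, $\phi$ is positive on each such box with probability at least $s^{-C}$. The shells contribute a factor of at least
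$$\exp\Big(-C\sum_sLs^{2\delta'-1}\log s\Big)\ge\exp(-CLs_0^{3\delta'-1})\ge e^{-CL/d}.\qquad∎$$

### 6.3. Proof of Theorem 1.1

The assertion about $g$ follows from Proposition 5.5 and Theorem A.

*Lower bound on the height.* Apply (6.1) with $d=\lfloor(d_x-1)/2\rfloor$ and $\gamma$ close to $\kappa$. By (S3), given the shield, $\phi-\gamma\log d$ dominates $\widehat\pi^0_U$ for some $B_r(x)\subset U\subset B_{2r}(x)$. By (2.3), $\widehat\pi^0_U(\phi_x\le-\frac\varepsilon2\log d)\le d^{-c}$. This gives the lower bound.

*Upper bound on the height.* Put $d=d_x$. By symmetry, assume that $x=(x_1,d)$. Define
$$H=\lceil(\kappa+\varepsilon)\log d\rceil,\qquad T=\varepsilon\log d,\qquad p=\pi^0_\Lambda(\phi_x\ge H+T).$$
Let $\Lambda'=\{1,\dots,2L\}^2$, $n=\lfloor L/d\rfloor$, and $y_i=x+(id,0)$ for $0\le i<n$. Each translate $\Lambda+(id,0)$ lies in $\Lambda'$, so $\pi^H_{\Lambda'}(\phi_{y_i}\ge H+T)\ge p$. By FKG,
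$$p^n\le\pi^H_{\Lambda'}\big(\phi_{y_i}\ge H+T\text{ for all }i\big)\le\frac{\widehat\pi^0_{\Lambda'}(\sum_i\phi_{y_i}\ge nT)}{\widehat\pi^0_{\Lambda'}(\phi\ge-H)}.$$

Inside $B_d(y_i)$ there is a unit flow of energy $O(\log d)$ from $y_i$ to the bottom side of this box, where $\phi=0$. Each edge is used by at most three of these flows. By (2.3), the numerator is at most $\exp(-cnT^2/\log d)$. By Lemma 6.2, the denominator is at least $e^{-Cn}$. Hence $p\le Cd^{-c\varepsilon^2}$, which is the upper bound after renaming $\varepsilon$.

*The maximum.* Take $x$ at the center of $\Lambda$ in the proof of the lower bound. Proposition 5.3, applied in $U$, gives $\max\phi\ge\gamma\log d+\gamma\log r$ with probability $1-o(1)$. Let $\gamma\uparrow\kappa$ and $\delta\downarrow0$.

For the other direction, let $H=\lceil(\kappa+\varepsilon)\log L\rceil$. By Lemma 5.1, $\max|\phi|\le H$ with $\widehat\pi^0_\Lambda$-probability $1-o(1)$. Therefore
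$$\pi^0_\Lambda\preceq\pi^H_\Lambda\qquad\text{and}\qquad\|\pi^H_\Lambda-\widehat\pi^H_\Lambda\|_{\rm TV}=o(1),\tag{6.2}$$
and so $\max\phi\le2H$ with $\pi^0_\Lambda$-probability $1-o(1)$. ∎

### 6.4. Proof of Theorem 1.2

(1) We may assume that $\varepsilon<\min\{\alpha,1-\alpha\}$. Put $d=\lfloor L^{\alpha+\varepsilon}/4\rfloor$, and choose $\gamma<\kappa$ such that $\gamma\log d\ge h$ for large $L$. By Proposition 6.1 and a union bound, with probability $1-o(1)$ no $*$-path with $\phi<h$ crosses the annulus $\{d<d_x\le3d\}$. By planar duality, this annulus contains a circuit with $\phi\ge h$ around its inner box. The external boundary of the cluster of this circuit is the required up-loop.

Now let $d_x\le L^{\alpha-\varepsilon}$. If an $h$ up-loop surrounds $x$, then either $\phi_x\ge h$, or $\{x\}$ is shielded from below at level $h$ in $\Lambda$. By (S3), the probability of this is at most $3\pi^0_\Lambda(\phi_x\ge h)$. Enlarge the square until $x$ is at distance $\lfloor L^{\alpha-\varepsilon}\rfloor$ from its complement. This can only increase the last probability, and Theorem 1.1 shows that it is $o(1)$.

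(2) The higher side of such a level line of diameter at least $L^{1-\delta}$ carries a $*$-path with $\phi\ge h$ and diameter at least $L^{1-\delta}/2$. The existence of such a $*$-path is an increasing event. Apply (6.2) with $H=\lceil\frac{1+\alpha}2\kappa\log L\rceil$, and then Lemma 4.3 with $M=h-H\ge c\log L$. The resulting bound is $CL^{4-c/\delta}+o(1)$, which tends to zero for small $\delta$. ∎

## 7. The cost of the wall

In this section we prove Theorem 1.3. Note that $\kappa^2/(2a)=1/\pi$; this is where the temperature cancels.

### 7.1. The height and the upper bound

Let $\nu=\widehat\pi^0_\Lambda(\cdot\mid\Omega)$. Then $\nu\preceq\pi^0_\Lambda$. Moreover, if $B$ is a box with $B\cup\partial B\subset D_L$, then $\nu$ dominates $\pi^0_B$ on $B$, as one sees by conditioning on the heights off $B$. The assertion about $\phi_x$ thus follows from Theorem 1.1.

Let $f$ be a smooth probability density with compact support in the interior of $D$, and let $f_L$ be the probability vector proportional to $f(\cdot/L)$. Since $\phi\ge0$ on $D_L$, the assertion just proved gives $\nu(\langle f_L,\phi\rangle\ge(\kappa-\varepsilon)\log L)\to1$. So, for large $L$,
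$$\widehat\pi^0_\Lambda(\Omega)\le2\,\widehat\pi^0_\Lambda\big(\langle f_L,\phi\rangle\ge(\kappa-\varepsilon)\log L\big).$$

Let $f_L'$ be the exit distribution from $\Lambda$ of simple random walk started from $f_L$, and put $v=f_L-f_L'$. Then $\langle v,\phi\rangle=\langle f_L,\phi\rangle$ under $\widehat\pi^0_\Lambda$. Also $\|v\|_\infty=O(1/L)$, so $\|v\|_{4/3}=O(L^{-1/4})$. Finally, $\mathcal E(v)$ converges to $I(f)=\langle f,(-\Delta)^{-1}f\rangle$, where $\Delta$ is now the Dirichlet Laplacian of the unit square.

Apply (2.2) and Proposition 3.1 to $(t\log L)v$, and optimize over $t$. This gives
$$\limsup_{L\to\infty}\frac{\log\widehat\pi^0_\Lambda(\Omega)}{\log^2L}\le-\frac{(\kappa-\varepsilon)^2}{2aI(f)}.$$
Since $D$ is Lipschitz, $\inf_fI(f)=1/\operatorname{cap}(D)$. The upper bound follows.

### 7.2. The lower bound

Fix $\varepsilon>0$ and $u\in C_c^\infty((0,1)^2)$ with $u=1$ near $D$. Choose $\eta>0$ such that $u=1$ within distance $3\eta$ of $D$, and $u=0$ within distance $3\eta$ of the boundary of the unit square. For a small $\delta>0$, to be chosen, put
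$$u_L=u(\cdot/L),\qquad M=\varepsilon\log L,\qquad h=\kappa\log L+6M,\qquad r=\lfloor\delta L\rfloor.$$
Below, a *small square* is a translate of the reference square $Q'$ of Section 4.1.

**Step 1** (*Paths follow the local averages*). Let $\mathcal B$ be the event that the following holds for $\phi$ or for $-\phi$. There are a number $k$ and a path in $B_{L+1}$ of diameter at least $\eta L$, such that $\phi\ge k+M$ on the path, while $\bar\phi_{Q'}\le k$ for every small square $Q'$ within distance $3r$ of the path.

Such a path contains $n=\lfloor\eta/(8\delta)\rfloor$ sites whose projections on one axis are at least $8r$ apart. From each of these sites, follow the path until the traversed part has diameter $r$. This gives $n$ images of the event $\mathcal I$, whose blocks have disjoint projections. By Proposition 4.1 and a union bound over the positions, for large $L$,
$$\mu(\mathcal B)\le(CL^2)^n\Big[\big(Cr^4e^{-\beta M^2/8}\big)^n+Cne^{-r}\Big]\le e^{-\beta nM^2/9}.\tag{7.1}$$

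**Step 2** (*Tilting*). Let $v_0=-(h/a)\Delta u_L$. Then $\|v_0\|_{4/3}=O(L^{-1/2}\log L)$, and for every charge $w$,
$$a\,\mathcal E(v_0,w)=h\langle u_L,w\rangle,\qquad\frac a2\mathcal E(v_0)=(1+o(1))\frac{h^2}{2a}\int|\nabla u|^2.$$
Define the probability measure $\widetilde\mu=e^{\langle v_0,\phi\rangle-F(v_0)}\mu$. By Cauchy–Schwarz and $F(v_0)\ge0$,
$$\widetilde\mu(\mathcal B)\le\mu(\mathcal B)^{1/2}e^{F(2v_0)/2}.$$
Here $F(2v_0)\le C\log^2L$, with $C$ independent of $\delta$. By (7.1), we can fix $\delta<\eta/10$ so small that $\widetilde\mu(\mathcal B)\to0$.

Let $w$ be a charge with $\mathcal E(w)=O(1)$ and $\|w\|_{4/3}\le L^{-1/4}$. For fixed $t$, Proposition 3.1 gives, uniformly in such $w$,
$$\log\widetilde\mu\big(e^{t\log L\,\langle w,\phi\rangle}\big)=th\log L\,\langle u_L,w\rangle+\tfrac a2t^2\mathcal E(w)\log^2L+o(\log^2L).$$
Hence $|\langle w,\phi\rangle-h\langle u_L,w\rangle|\le M$, except with $\widetilde\mu$-probability $e^{-c\log^2L}$.

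Apply this to $w=v_0/\log L$, and to the charges of $\bar\phi_{Q'}-X_L$ for all small squares $Q'\subset B_{2L}$. With $\widetilde\mu$-probability $1-o(1)$, the event $\mathcal B$ fails and
$$\langle v_0,\phi\rangle\le a\mathcal E(v_0)+\varepsilon\log^2L,\qquad\big|\bar\phi_{Q'}-X_L-h\,\overline{(u_L)}_{Q'}\big|\le M\quad\text{for all }Q'.\tag{7.2}$$

**Step 3** (*Two shields*). Let $D_L^+$ be the $2\eta L$-neighborhood of $D_L$. Let $\mathcal S$ be the event that both of the following hold:

- $\{x\in\Lambda:d_x>2\eta L\}$ is shielded from above at level $X_L+2M$ in $\Lambda$;
- $D_L$ is shielded from below at level $X_L+h-2M$ in $D_L^+$.

Suppose that (7.2) holds and that one of these shields is missing. By (S1), there is then a path of diameter at least $\eta L$ that violates the corresponding level. The function $u_L$ vanishes on the small squares near this path in the first case, and equals $1$ on them in the second. In both cases $\mathcal B$ occurs.

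So, with $\widetilde\mu$-probability $1-o(1)$, both $\mathcal S$ and (7.2) hold. Undo the tilt, using $F(v_0)=\frac a2\mathcal E(v_0)+o(\log^2L)$. For large $L$,
$$\mu(\mathcal S)\ge\tfrac12e^{F(v_0)-a\mathcal E(v_0)-\varepsilon\log^2L}\ge\exp\Big(-\frac{h^2}{2a}\int|\nabla u|^2-2\varepsilon\log^2L\Big).$$

**Step 4** (*Returning to $\Lambda$*). The outer shield is determined by the heights off $D_L^+$. Apply (S3) to the inner shield. By Lemma 5.1, with conditional probability at least $\frac12$,
$$\phi\ge X_L+h-2M-(\kappa+\varepsilon)\log L=X_L+3M\qquad\text{on }D_L.$$
Now apply (S3) to the outer shield. It gives some $U\subset\Lambda$ with $\widehat\pi^0_U(\phi\ge M\text{ on }D_L)\ge\frac12\mu(\mathcal S)$. By Lemma 2.2,
$$\widehat\pi^0_\Lambda(\Omega)\ge\widehat\pi^0_\Lambda(\phi\ge1\text{ on }D_L)\ge\widehat\pi^0_U(\phi\ge1\text{ on }D_L)\ge\tfrac12\mu(\mathcal S).$$
Letting $\varepsilon\to0$ and optimizing over $u$, we obtain
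$$\liminf_{L\to\infty}\frac{\log\widehat\pi^0_\Lambda(\Omega)}{\log^2L}\ge-\frac{\kappa^2}{2a}\operatorname{cap}(D)=-\frac1\pi\operatorname{cap}(D).$$
This completes the proof of Theorem 1.3. ∎
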